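\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{nota}{Notations}

\begin{document}
\title{Exact Lagrangians which are knotted in $P$ and unknotted in $P\times\R$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Hamiltonian isotopy class of an exact Lagrangian in $P$ is not determined by its smooth isotopy class together with the Legendrian isotopy class of its lift to $P\times\R$. For $n\geq6$ we find infinite families of examples in $\R^{2n}$, among the fillings of a Legendrian in $\R^{2n-1}$, and among discs equal to a cotangent fibre at infinity. For $n\geq4$ we find infinite families of closed examples in Weinstein $2n$-manifolds. They are distinguished by linking and self-linking invariants with values in stable pseudoisotopy groups.
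\end{abstract}
\tableofcontents

\section{Introduction}

An exact Lagrangian in an exact symplectic manifold $(P,d\lambda)$ lifts to a Legendrian in the contactization $(P\times\R,dz-\lambda)$, and a Hamiltonian isotopy lifts to a Legendrian isotopy. A general Legendrian isotopy has more freedom, because its projection to $P$ may acquire double points.

The usual tools for distinguishing exact Lagrangians do not notice this freedom. Generating families and microlocal sheaves persist along Legendrian isotopies \cite{Ch,GKS}, and Floer complexes are commonly studied through Legendrian lifts \cite{DR,CDGG}. To know how much of the geometry can be captured by a category such as Legout's category of Lagrangian cobordisms \cite{L}, one should therefore ask whether the lift determines the Lagrangian up to Hamiltonian isotopy. We prove that it does not, even in $\R^{2n}$.

\begin{defi}
Two embedded exact Lagrangians in $P$ are \emph{twins} if they are smoothly isotopic and have Legendrian isotopic lifts to $P\times\R$. Both isotopies are required to have compact support.
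\end{defi}

The closest earlier work is that of Eliashberg and Gromov \cite{EG}. They used generating families to attach stable pseudoisotopies to Lagrangians disjoint from the zero section of a cotangent bundle. The linking invariant of Section \ref{sec:lk} is a variant of their construction. A Floer-theoretic version with values in $\mathrm{Wh}_2$ is due to Sullivan \cite{Su}, and Courte and Porcelli \cite{CP} use related invariants to constrain families of nearby Lagrangians. What we add is a way to link a connected Lagrangian with itself, and a proof that no Hamiltonian isotopy undoes this.

Infinite families of fillings were found by Casals and Gao \cite{CG} and, in higher dimensions, by Golovko \cite{Go}. Those fillings are distinguished by sheaves or augmentations. Courte \cite{Co} studied a question in the opposite direction, and found distinct Legendrians with Hamiltonian isotopic cylinders. The recent counterexample to the nearby Lagrangian conjecture \cite{OA}, which lives in a large dimension, is not used here.\\

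\noindent\textbf{Conormal bundles and fillings:} Our main result takes place in $\R^{2n}=T^*\R^n$.

\begin{teo}\label{teo:con}
Let $n\geq6$ and let $W\subset\R^{n-1}\times\{0\}$ be a closed connected submanifold with $b_1(W)>0$, for instance a circle. The conormal bundle $T^*_W\R^n$ has infinitely many twins, no two of which are related by a compactly supported symplectomorphism.
\end{teo}

\begin{coro}\label{coro:fill}
For $n\geq6$ there is a Legendrian $S^1\times S^{n-2}$ in the standard contact $\R^{2n-1}$ with infinitely many exact Lagrangian fillings in $\R\times\R^{2n-1}$ which are twins and are pairwise not Hamiltonian isotopic.
\end{coro}

\noindent\textbf{Cotangent fibres:} A Lagrangian plane in $T^*\R^2$ which equals a fibre at infinity is Hamiltonian isotopic to that fibre \cite{EP}. The same holds over open surfaces of finite type \cite{CDR}. In higher dimensions we have the following.

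\begin{teo}\label{teo:fib}
For $n\geq6$, a fibre of $T^*(S^2\times T^{n-2})$ has infinitely many twins which are pairwise not Hamiltonian isotopic.
\end{teo}

\noindent\textbf{Closed Lagrangians:} Let $S=\C\setminus\{\pm1\}$ with a complete Weinstein structure, and let $N_3=(S^1\times S^2)\#(S^1\times S^2)$.

\begin{teo}\label{teo:closed}
Let $M_0=T^{n-1}$ with $n\geq6$, or $M_0=N_3\times T^{n-4}$ with $n\geq4$. Then $S\times T^*M_0$ contains infinitely many closed exact Lagrangians diffeomorphic to $S^1\times M_0$ which are twins and are pairwise not Hamiltonian isotopic.
\end{teo}

In the first case these are exact tori in the affine variety $(\C\setminus\{\pm1\})\times(\C^*)^{n-1}$.

All the examples come from one construction. We move a Lagrangian until two of its sheets are the graphs of $0$ and $dx$ over some $N\times\R$. We then replace $x$ by another function without critical points, that is, by a pseudoisotopy of $N$. The Legendrian lift does not see the change, because the two sheets lie at different heights.

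The main difficulty in detecting the change is that a Lagrangian may have many generating families. We avoid classifying them by showing that, for the initial Lagrangian, the relevant part of the invariant vanishes for \emph{every} generating family. This is the step which restricts us to the Lagrangians above. We obtain no statement about arbitrary fillings, about closed Lagrangians in cotangent bundles, or for $n\leq3$.

\section{Background}

\subsection{Geometric set-up}

Lagrangians are properly embedded, and isotopies have compact support, unless we say otherwise. We write $L\sim L'$ for Hamiltonian isotopy, and we set $m=n-1$. In families, all compact sets and bounds are uniform. We use three standard facts.
\begin{itemize}
\item An isotopy of exact Lagrangians, with primitives fixed outside a compact set, is induced by a Hamiltonian isotopy supported near the part which moves.
\item Two Lagrangian embeddings of a closed disc in a connected symplectic manifold differ by a Hamiltonian diffeomorphism.
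\item A complete Hamiltonian isotopy can be cut off to have compact support without changing its time one map, or the inverse of that map, on a given compact set.
\end{itemize}

\subsection{Pseudoisotopies}\label{sec:psi}

Let $V$ be a connected manifold without boundary, and let $x$ be the last coordinate on $V\times\R$. Consider the diffeomorphisms of $V\times\R$ which are the identity for $x\ll0$ and over the complement of a compact subset of $V$, and which preserve $\partial_x$ for $x\gg0$. Their isotopy classes form the usual group $\Cc(V)$ of components of the space of compactly supported pseudoisotopies.

A function $f$ on $V\times\R$ is \emph{nonsingular} if it has no critical point and $\partial_xf>0$ outside a compact set. Choose a vector field $Z$ with $df(Z)>0$ which equals $\partial_x$ outside a compact set. Each trajectory of $Z$ leaves this set in both directions. Hence there is a unique diffeomorphism $\Phi_Z$ as above which takes $\partial_x$ to $Z$, and we put $[f]=[\Phi_Z]\in\Cc(V)$. The choices of $Z$ given $f$, and of $f$ given $Z$, are convex. So two nonsingular functions have the same class exactly when a path of nonsingular functions joins them.

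A \emph{plug} is a function $g=x+k$ without critical points, where $k$ has compact support. Every class contains a plug, which is unique up to paths of plugs \cite{Ce}. Placing two plugs over disjoint intervals of $\R$ multiplies their classes; we call this \emph{stacking}. Put
$$k_\tau(y,x)=\tau k(y,x/\tau),\qquad 0<\tau\leq1.$$
The plugs $x+k_\tau$ all have the same class. As $\tau\to0$, the function $k_\tau$ tends to $0$ uniformly and $dk_\tau$ stays bounded.

Let $\nu=\nu_+\oplus\nu_-$ be a Euclidean vector bundle over $V$ with the form $Q(\xi)=|\xi_+|^2-|\xi_-|^2$. A function $f=Q+a$ on $\nu\times\R$ is \emph{admissible} if there is a compact $K\subset V\times\R$ such that $a$ and $\partial_\xi a$ are bounded over $K$, and $\partial_xa>0$ over its complement. Suppose that $f$ has no critical point, and put
$$\widehat f=Q+\chi a+(1-\chi)x.$$
Here $\chi(\xi)\in[0,1]$ has bounded support, equals $1$ on a large ball, and has small differential. Then $\widehat f$ is nonsingular. Indeed $\partial_x\widehat f>0$ over the complement of $K$, and $\partial_\xi\widehat f\neq0$ at the points over $K$ outside the ball. By convexity, $[\widehat f\,]\in\Cc(\nu)$ does not depend on $\chi$.

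In particular we obtain a map $\sigma_Q:\Cc(V)\to\Cc(\nu)$, $[g]\mapsto[\widehat{Q+g}]$. It respects stacking, so it is a homomorphism. For the trivial line bundle, $\sigma_{\xi^2}$ and $\sigma_{-\xi^2}$ are the classical positive and negative suspensions. The \emph{stable group} $\Pc(V)$ is the colimit of the groups $\Cc(V\times\R^i)$ under $\sigma_{\xi^2}$. We use the following known results.

\begin{teo}\label{teo:HW}\leavevmode
\begin{enumerate}
\item[(a)] \textup{\cite{HW,H}} $\Pc$ is a homotopy functor to abelian groups. Open embeddings act by extension by the identity, and the inclusion $V\to V\times\R$ acts by $\sigma_{\xi^2}$. Moreover $\sigma_{-\xi^2}=-\sigma_{\xi^2}$.
\item[(b)] \textup{\cite{HW,I1}} For a torus $T$, the second obstruction gives an isomorphism $\Pc(T)\cong\Z_2[\pi_1T]/\Z_2[1]$, natural for maps between tori.
\item[(c)] \textup{\cite{HW}} The map $\Cc(S^1\times\R^{m-1})\to\Pc(S^1)$ is onto for $m\geq5$.
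\item[(d)] \textup{\cite[Sections 2--4]{I2}} The image of $\Cc(N_3)\to\Pc(N_3)$ is not finitely generated.
\end{enumerate}
\end{teo}

Part (b) is the Hatcher--Wagoner formula, given that $\pi_2T$ and $\mathrm{Wh}_2(\pi_1T)$ vanish. For (d), Igusa defines a stable invariant with values in the free abelian group on the nontrivial conjugacy classes of $\pi_1N_3$. He realizes, up to sign, the class of each nontrivial element of the fundamental group of the second summand. Part (d) is used only for the second family in Theorem \ref{teo:closed}.

For an admissible function $f=Q+a$ without critical points we define
$$\theta(f)=(-1)^{\rk\nu_-}[\widehat f\,]\in\Pc(\nu)=\Pc(V).$$
This class is constant along paths of such functions.

\begin{lem}\label{lem:T}
The map $(-1)^{\rk\nu_-}\sigma_Q$ induces an injective endomorphism $T_Q$ of $\Pc(V)$, which depends only on the stable isomorphism classes of $\nu_\pm$. The class $\theta(f)$ does not change when a nondegenerate quadratic form on some $\R^i$ is added to $f$.
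\end{lem}

\begin{proof}
Let $Q'$ be a form on a second bundle, and let $\chi'(\xi')$ be a cutoff of much larger radius than $\chi$. Consider the functions
$$Q'+\chi'\big(Q+\chi(a-x)\big)+x\qquad\text{and}\qquad Q'+Q+\chi\chi'(a-x)+x.$$
They have the same $x$-derivative, and they agree where $\chi'=1$. Where $\chi'\neq1$ and the $x$-derivative is not positive, the term $Q'$ dominates the $\xi'$-derivative. So their linear interpolation is nonsingular, and $\sigma_{Q'}[\widehat f\,]=[\widehat{Q'+f}]$.

Together with Theorem \ref{teo:HW}(a), this proves the last assertion. It also gives $\sigma_{Q'}\sigma_Q=\sigma_{Q\oplus Q'}$. Hence $\sigma_Q$ passes to the stable groups, and $T_Q$ is unchanged by adding trivial lines to $\nu_\pm$. Finally, choose $Q'$ so that both eigenbundles of $Q\oplus Q'$ are trivial. Then $\sigma_{Q'}\sigma_Q=\pm\id$ stably, so $T_Q$ is injective.
\end{proof}

\begin{nota}
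For a compact connected manifold $N$, possibly with boundary, $\Cc(N)$ and $\Pc(N)$ refer to its interior. We write $\Tc(N)$ for the set of all maps $\pm T_Q$. We call $N$ \emph{good} if $\widetilde{KO}(N)$ is finite and the image of $\Cc(N)$ in $\Pc(N)$ is not finitely generated. In that case $\Tc(N)$ is finite. By Theorem \ref{teo:HW}, the manifold $S^1\times D^{m-1}$ is good for $m\geq5$, and $N_3\times D^{m-3}$ is good for $m\geq3$.
\end{nota}

The next lemma computes the effect of a local modification.

\begin{lem}\label{lem:loc}
Let $f$ be admissible on $\nu\times\R$, without critical points. Let $\mu\to U$ be a bundle with a form $q$, let $\mu_r$ be its open disc bundle of radius $r$, and let $I$ be an open interval. Suppose that $j:\mu_r\times I\to\nu\times\R$ is an open embedding with
$$f\circ j=\mathrm{const}+q(\zeta)+\ep x,\qquad\ep>0.$$
Let $g=x+k$ be a plug with $k$ supported in $U\times I$. Let $\beta(|\zeta|)$ be a cutoff supported in $[0,r)$ and equal to $1$ near $0$, such that $\ep|k|\,|\beta'(t)|<2t$ for $t>0$. Then $f'=f+\ep k\beta$ has no critical point, and
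$$\theta(f')=\theta(f)\pm j_*T_q[g],$$
where $j$ also denotes the induced map $U\to V$.
\end{lem}

\begin{proof}
By the inequality, a critical point of $f'$ in the chart has $\zeta=0$. There $f'=\mathrm{const}+\ep g$, so there is none. We may replace $f$ by $\widehat f$ and assume that $0\in I$. Replacing $k$ by $k_\tau$ and $\beta(t)$ by $\beta(t/\sqrt\tau)$ preserves the inequality. We may therefore assume that $k\beta$ is supported as close as we like to $K\times\{0\}$, where $K$ is a fixed compact subset of the zero section of $\mu$.

Choose $Z$ for $f$ equal to $j_*\partial_x$ near $j(K\times\{0\})$. This set lies in a level set of $f$, so each trajectory meets it at most once. Hence, near $K\times\{0\}$,
$$\Phi_Z^{-1}\circ j(u,x)=(i(u),x+t(u))=:\iota(u,x),$$
where $i$ is an open embedding into $\nu$ of a neighbourhood $U'$ of $K$ in $\mu$. The map $i$ is homotopic to the one induced by $j$.

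Let $Z_0$ be a vector field for the nonsingular function $q+\ep(x+k\beta)$ on $U'\times\R$, equal to $\partial_x$ away from the support of $k\beta$. Replacing $j_*\partial_x$ by $j_*Z_0$ turns $Z$ into a vector field $Z'$ for $f'$. Then
$$\Phi_{Z'}=\Phi_Z\circ(\iota\,\Phi_{Z_0}\,\iota^{-1}),$$
where the second factor is extended by the identity. Thus $[f']=[f]\cdot i_*[\Phi_{Z_0}]$. The pairs $(\ep,\beta)$ satisfying the inequality, with $\beta$ of arbitrary compact support, form a connected set which contains $(1,\chi)$. So the image of $[\Phi_{Z_0}]$ in $\Cc(\mu)$ is $\sigma_q[g]$.
\end{proof}

\subsection{Generating families}\label{sec:gf}

Let $E\to M$ be a bundle with closed fibres. A \emph{generating family} is a function $F=Q(\xi)+a$ on $E\times\R^i$ such that:
\begin{itemize}
\item $Q$ is a nondegenerate quadratic form;
\item $a$ and each of its derivatives are bounded over compact subsets of $M$;
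\item the fibrewise differential of $F$ is transverse to zero.
\end{itemize}
The fibrewise critical locus $\Sigma_F$ is proper over $M$. The differential of $F$ gives a Lagrangian immersion $\Sigma_F\to T^*M$, and we say that $F$ \emph{generates} this immersion. Adding a nondegenerate quadratic form in new variables is called \emph{stabilization}.

The following is the lifting theorem of Sikorav \cite{Si} and Chekanov \cite{Ch}. We recall the argument because we need control at infinity.

\begin{lem}\label{lem:lift}
Let $\varphi$ be a Hamiltonian diffeomorphism of $T^*M$. There is a Hamiltonian isotopy $\varphi_t$ from $\id$ to $\varphi$ with the following property. If $F$ generates $L$, there is a path of generating families $F_t$ of $\varphi_t(L)$, such that $F_0$ is a stabilization of $F$ and $F_t=F_0$ over the complement of a compact subset of $M$.
\end{lem}

\begin{proof}
By fragmentation \cite{Ba} and subdivision, it suffices to treat a $C^1$-small isotopy supported over a chart $\R^n\subset M$. Trivialize $E$ there, and write $e$ for all the fibre variables. There are compactly supported functions $S_t(y,w)$, with $S_0=0$, such that
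$$\varphi_t(y+\partial_wS_t,\,w)=(y,\,w+\partial_yS_t).$$
Let $b:\R^n\to\R^n$ have compact support and equal the identity near all values of $\partial_wS_t$. Put
$$F_t=F(y+b(v),e)-v\cdot w+S_t(y,w).$$
The fibrewise critical points are given by $v=\partial_wS_t$, $w=\partial_yF(y+v,e)$ and $\partial_eF(y+v,e)=0$. These equations are transverse, and they show that $F_t$ generates $\varphi_t(L)$.

By Hadamard's formula, $F(y+b(v),e)-F(y,e)=v\cdot\Gamma$, where $\Gamma$ and its derivatives are bounded for bounded $y$. In the variable $w'=w-\Gamma$ we have
$$F_t=F(y,e)-v\cdot w'+S_t(y,w'+\Gamma).$$
This has the required form, and it extends over $M$ by $F-v\cdot w'$.
\end{proof}

We say that $F_1$ is obtained from $F$ by \emph{transport}.

\begin{nota}
From now on $M=M_0\times\R$ and $E=E_0\times\R$, for a bundle $E_0\to M_0$. The coordinates on $T^*M=T^*M_0\times T^*\R$ are $(y,\eta,x,p)$. A family $F$ has \emph{slope} $c$ if $\partial_xF=c$ over the complement of a compact subset of $M$. We put $V=E_0\times_{M_0}E_0$. The fibrewise difference $(F\ominus G)(e,e')=F(e)-G(e')$ is a function on some $V\times\R^i\times\R$. Its critical points are the pairs in $\Sigma_F\times_M\Sigma_G$ with the same image in $T^*M$.
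\end{nota}

\section{The Lagrangians $L[g]$}

\subsection{Definition of $L[g]$}\label{sec:def}

Let $N$ be a compact connected $m$-manifold, and let $N^+$ be $N$ with an open collar attached. For $r,\delta>0$ put
$$\Omega=\{|\eta|<r,\ |x|<\delta,\ -1<p<2\}\subset T^*N^+\times T^*\R.$$

\begin{defi}
An \emph{overlap} of an exact Lagrangian $L\subset P$ is a symplectic embedding $\Omega\to P$ such that $L\cap\Omega$ consists of the two sheets $A=\{\eta=0,\ p=1\}$ and $B=\{\eta=0,\ p=0\}$. It is \emph{standard} if $P=T^*M$, the manifold $N^+$ is open in $M_0$, and the embedding is the inclusion.
\end{defi}

We also use overlaps of a pair $(\La_0,\La_1)$ of disjoint immersed Lagrangians. This means that $\La_0\cap\Omega=A$ and $\La_1\cap\Omega=B$, each covered once.

The sheet $A$ is the graph of $dx$. Suppose that we replace it by the graph of $du$, where $u-x$ has compact support. The double points of the result are the critical points of $u$. At such a point the heights of the two sheets of the Legendrian lift differ by $u+c$, for a constant $c$ independent of $u$. After translating the coordinate $x$ and decreasing $\delta$, we may assume that $c\neq0$.

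Fix a small open interval $I$ around $0$ and a function $g_0=x-b_1(y)b_2(x)$ as follows. The cutoff $b_1$ has compact support and equals $1$ on $N$. The function $b_2$ has compact support in $(-\delta,\delta)$, equals $x$ on $I$, and satisfies $-\frac12\leq b_2'\leq1$ and $|b_2\,db_1|<r/2$. Then $g_0=0$ on $N\times I$, we have $\partial_xg_0\geq0$, and the graph of $dg_0$ lies in $\Omega$.

Let $g=x+k$, with $k$ compactly supported in the interior of $N\times I$. For small $\ep>0$, let $L^\ep[g]$ be obtained from $L$ by replacing $A$ with the graph of the differential of
$$u=(1-\ep)g_0+\ep g.$$
On $N\times I$ we have $u=\ep g$, and elsewhere $\partial_xu\geq\ep$. So $L^\ep[g]$ is embedded exactly when $g$ is a plug. Its Hamiltonian isotopy class then depends only on $[g]\in\Cc(N)$, and we write $L[g]$. Letting $\ep$ increase to $1$ shows that $L[x]\sim L$. The same definitions and remarks apply to pairs $(\La_0[g],\La_1)$.

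\begin{prop}\label{prop:twin}
There is a normal subgroup $\Cc_0(N)\subset\Cc(N)$ with finitely generated quotient, such that $L[g]$ is a twin of $L$ whenever $[g]\in\Cc_0(N)$.
\end{prop}

\begin{proof}
Consider the exact immersed Lagrangians $L^\ep[x+tk]$ for $t\in[0,1]$. At their double points $|u|=\ep|x+tk|$, which is less than $|c|$ for small $\ep$. Their lifts are therefore embedded, and form a Legendrian isotopy.

Now consider the nowhere vanishing $1$-forms on $N\times\R$ which equal $dx$ outside a compact subset of the interior. Under stacking, their homotopy classes form the fundamental group of a space of sections of a sphere bundle over $(N,\partial N)$. This group is polycyclic by obstruction theory. Let $\Cc_0(N)$ be the kernel of $[g]\mapsto[dg]$.

If $[g]\in\Cc_0(N)$, join $dg$ to $dx$ by such forms $\alpha_t$. After rescaling, they equal $dx$ outside $N\times I$. The graphs of $(1-\ep)dg_0+\ep\alpha_t$ avoid $B$, and give a smooth isotopy from $L^\ep[g]$ to $L^\ep[x]$.
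\end{proof}

\begin{lem}\label{lem:count}
Suppose that $N$ is good, and that the following holds:
\begin{equation}\label{eq:star}
L[g]\sim L[g']\quad\Longrightarrow\quad T[g]=T'[g']\ \text{ in }\Pc(N),\text{ for some }T,T'\in\Tc(N).
\end{equation}
Then $L$ has infinitely many twins which are pairwise not Hamiltonian isotopic.
\end{lem}

\begin{proof}
The image of $\Cc_0(N)$ in $\Pc(N)$ is infinite, since otherwise the image of $\Cc(N)$ would be finitely generated. The set $\Tc(N)$ is finite and consists of injective maps. So by \eqref{eq:star}, each Hamiltonian isotopy class accounts for finitely many elements of $\Pc(N)$.
\end{proof}

\subsection{Creating an overlap}\label{sec:create}

Let $P=T^*M_0\times\Sigma$, where $\Sigma$ is the plane $\R^2$ or the cylinder $\R\times\R/\Z$, with coordinates $(x,p)$. Let $L=L_0\times\{p=0\}$, and let $N\subset M_0$ be a compact connected domain. Suppose that we have Hamiltonian diffeomorphisms $\varphi_A,\varphi_B$ of $T^*M_0$ such that $\varphi_A(L_0)$ and $\varphi_B(L_0)$ both contain the zero section over a neighbourhood of $N$.

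Choose a Hamiltonian isotopy $\varphi^t$, generated by $H_t$, with $\varphi^0=\id$, $\varphi^1=\varphi_A$ and $\varphi^2=\varphi_B$. Let $t(x)$ be a compactly supported function with very small derivative, equal to $1$ on an interval $I_A$ and to $2$ on an interval $I_B$. With the appropriate sign convention for $H_t$, the suspension
$$\Psi(w,x,p)=\big(\varphi^{t(x)}(w),\ x,\ p-t'(x)H_{t(x)}(\varphi^{t(x)}(w))\big)$$
is the time one map of a complete Hamiltonian isotopy. The projection of $\Psi(L)$ to $\Sigma$ lies in a thin strip around $\{p=0\}$. Over $I_A$ and $I_B$, the Lagrangian $\Psi(L)$ equals $\varphi_A(L_0)\times I_A$ and $\varphi_B(L_0)\times I_B$.

Take an embedded arc in $\Sigma$ which crosses $I_B$ and $I_A$ once each and is otherwise disjoint from this projection. In the cylinder, let it run around from one side of the strip to the other. Thicken it to an area-preserving rectangle $(-\delta,\delta)\times(-1,2)$ in which $I_B$ and $I_A$ appear as $\{p=0\}$ and $\{p=1\}$. The product of this rectangle with a small neighbourhood of the zero section over $N^+$ is an overlap of $\Psi(L)$. Its sheet $A$ comes from $\varphi_A(L_0)$, and its sheet $B$ from $\varphi_B(L_0)$.

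If $\Sigma$ is the plane, a further Hamiltonian diffeomorphism of $\Sigma$ makes the overlap standard. Finally, we cut off these isotopies outside a compact set, which may be as large as we wish. We obtain $L'\sim L$ with the same overlap, and we write $L[g]$ for $L'[g]$.

\section{Linking and self-linking}

\subsection{Definition of the linking class}\label{sec:lk}

Let $F$ and $G$ have slopes $c_0>c_1$ and generate disjoint immersed Lagrangians $\La_0,\La_1$. Then $F\ominus G$ is admissible and has no critical point. We define
$$\lk(F,G)=\theta(F\ominus G)\in\Pc(V).$$
This class does not change under stabilization, nor when both families are transported by the same Hamiltonian diffeomorphism. We call the pair \emph{split} if a Hamiltonian diffeomorphism takes $\La_0$ into $\{p>p_0\}$ and $\La_1$ into $\{p<p_0\}$, for some $p_0$.

\begin{lem}\label{lem:split}
If the pair is split, then $\lk(F,G)=0$.
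\end{lem}

\begin{proof}
After transport, the two Lagrangians are separated by $\{p=p_0\}$. Then $F\ominus G+sx$ has no critical point for any $s\geq0$. For large $s$ its $x$-derivative is positive everywhere, so its class is represented by $Z=\partial_x$.
\end{proof}

\subsection{Definition of the self-linking class}

Let $F$ have slope $0$ and generate an embedding with image $L$. The critical set of $F\ominus F$ is the diagonal $\Delta\cong\Sigma_F$. The kernel of the Hessian is identified with $TL$, so $\Delta$ is a Morse--Bott critical manifold.

A \emph{framing} is a function $h$ on $\Sigma_F$ which has no critical point and equals $x$ outside a compact set. Extend $h$ from $\Delta$ to a function $H$ on the domain of $F\ominus F$. We require that $H-x$ and its derivatives are bounded, and vanish over the complement of a compact subset of $M$. Then $F\ominus F+sH$ is admissible for $s>0$.

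For small $s$ this function has no critical point. Indeed, as $s\to0$, critical points would stay in a compact set and accumulate at a point of $\Delta$. In a Morse--Bott chart, differentiation in the horizontal directions shows that this point would be critical for $h$. We define
$$\slk(F,h)=\theta(F\ominus F+sH)\in\Pc(V),\qquad 0<s\ll1.$$
The argument is uniform in compact families. So the class is independent of $H$, and it does not change under stabilization or under transport of $(F,h)$.

\begin{lem}\label{lem:diag}
Let $F$ be any family of slope $0$ generating an embedded product $L_0\times\{p=0\}$. Then $\slk(F,x)=0$. For every framing $h$, the class $\slk(F,h)$ lies in the image of the map $\Pc(E_0)\to\Pc(V)$ induced by the diagonal.
\end{lem}

\begin{proof}
Since $p=0$ on the Lagrangian, $F\ominus F+sx$ has no critical point for any $s>0$. Hence $\slk(F,x)=0$, as in Lemma \ref{lem:split}.

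A general framing is a plug $h=x+k$ on $\Delta\cong L_0\times\R$. Choose a Morse--Bott chart $\mu_r\times I'$ around a relatively compact set $U\times I'\subset\Delta$ containing the support of $k$. In this chart $F\ominus F=q(\zeta)$. Choose the extension $H_0$ of $x|_\Delta$ to be the coordinate of $I'$ in the chart. Then $H_0+k\beta$ extends $h$. For small $s$, Lemma \ref{lem:loc} applies with $\ep=s$, and gives $\slk(F,h)=\pm j_*T_q[h]$. The map $j:U\to V$ factors through the diagonal.
\end{proof}

\subsection{Behaviour under insertion of a plug}

Consider a standard overlap, and generating families for $L^\ep[g]$ or for $(\La_0^\ep[g],\La_1)$. We keep the names $A$ and $B$ for the two sheets. They lift to the fibrewise critical loci, and so give two sections of $E_0$ over $N$, up to homotopy. These define a map $j:N\to V$. Exchanging the two sections gives a map $\bar\jmath$.

\begin{prop}\label{prop:ins}
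Let $g$ and $g_1$ be plugs, and let $\ep$ be sufficiently small in terms of $g$ and $g_1$. In each of the following cases there are a plug $g_2$, obtained by stacking $g$ with a rescaled copy of $g_1$, and a map $T\in\Tc(N)$ with the stated property.
\begin{enumerate}
\item Suppose that $F,G$ have slopes $c_0>c_1$ and generate $(\La_0^\ep[g],\La_1)$. Then $\La_0^\ep[g_2]$ has a generating family $F'$ with
$$\lk(F',G)=\lk(F,G)+j_*T[g_1].$$
\item Suppose that $F$ has slope $0$ and generates $L^\ep[g]$, and that $h$ is a framing. Then $L^\ep[g_2]$ has a generating family $F'$ with
$$\slk(F',h)\in\slk(F,h)+j_*T[g_1]+\bar\jmath_*\Pc(N).$$
\end{enumerate}
In both cases $F'-F$ has compact support and $\Sigma_{F'}=\Sigma_F$.
\end{prop}

\begin{proof}
Choose an open interval $J\subset I$ over which $g=x$. Let $k_\tau$ be the rescaling of $g_1-x$, translated so that it is supported over $J$. The differentials $dk_\tau$ are bounded. So for small $\ep$, the graphs of $\ep\,d(x+vk_\tau)$ lie in $\Omega$ for all $v\in[0,1]$ and all small $\tau$. We choose $\tau$ below, depending on $F$ and $G$, and put $g_2=g+k_\tau$.

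We first prove (2). Over $N\times J$ the two sheets are graphs, so $F$ is fibrewise nondegenerate along them. The parametrized Morse lemma gives disjoint fibrewise tubular neighbourhoods $U_A$ and $U_B$ of their lifts, with
$$F|_{U_A}=\mathrm{const}+\ep x+q_A,\qquad F|_{U_B}=\mathrm{const}+q_B.$$
Let $\beta_A$ be a radial cutoff on $U_A$, and put $F'=F+\ep k_\tau\beta_A$. Since $k_\tau\to0$ uniformly, we have $\Sigma_{F'}=\Sigma_F$ for small $\tau$. Thus $F'$ generates $L^\ep[g_2]$.

Let $\beta_{AB}$ and $\beta_{BA}$ be radial cutoffs on $U_A\times_MU_B$ and $U_B\times_MU_A$. For $v\in[0,1]$ put
$$w_v=(1-v)\big(\beta_A(e)-\beta_A(e')\big)+v(\beta_{AB}-\beta_{BA}),\qquad D_v=F\ominus F+\ep k_\tau w_v.$$
Then $D_0=F'\ominus F'$. Where the fibrewise differential of $w_v$ is nonzero, that of $F\ominus F$ is bounded away from zero. So for small $\tau$, the fibrewise critical set of $D_v$ is $\Sigma_F\times_M\Sigma_F$. Near this set $w_v$ is locally constant. We look for the critical points $(e,e')$ of $D_v$ over $N\times J$.
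\begin{itemize}
\item If both or neither of $e,e'$ lie on $A$, then $w_v=0$ nearby. A critical point therefore has $e=e'$.
\item Suppose that only $e$ lies on $A$. Then $w_v\in[0,1]$, and at a critical point the image of $e'$ is $\ep\,d(x+w_vk_\tau)\in\Omega$. So $e'$ lies on $B$. But then $w_v=1$ and $d(x+k_\tau)=0$, which is impossible.
\item The case where only $e'$ lies on $A$ is symmetric.
\end{itemize}
Thus every $D_v$ has critical set $\Delta$ and equals $F\ominus F$ near $\Delta$. It follows that $\slk(F',h)=\theta(D_1+sH)$ for small $s$.

The two charts $U_A\times_MU_B$ and $U_B\times_MU_A$ stay away from $\Delta$, so we may take $H=0$ on them. Then $D_1+sH$ is obtained from $F\ominus F+sH$ by two modifications as in Lemma \ref{lem:loc}. The first uses the plug $x+k_\tau$, and contributes $\pm j_*T_{q_A\oplus(-q_B)}[g_1]$. The second uses the coordinate $x'=-x$ and the plug $x'-k_\tau(y,-x')$, and contributes an element of $\bar\jmath_*\Pc(N)$.

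For (1), take $U_B$ in the domain of $G$. Put $w_v=(1-v)\beta_A(e)+v\beta_{AB}$ and $D_v=F\ominus G+\ep k_\tau w_v$. The same argument shows that $D_v$ has no critical point. One application of Lemma \ref{lem:loc} gives the formula.
\end{proof}

\begin{prop}\label{prop:pair}
Let $(\La_0,\La_1)$ and $(\La_0',\La_1')$ be split pairs with the same standard overlap. Suppose that the first pair has generating families of slopes $c_0>c_1$, and that $(\La_0[g],\La_1)\sim(\La_0'[g'],\La_1')$. Then
$$j_*T[g]=j'_*T'[g']\quad\text{in }\Pc(V)$$
for some $T,T'\in\Tc(N)$. Here $j$ and $j'$ are defined by generating families of $(\La_0[x],\La_1)$ and $(\La_0'[g'],\La_1')$.
\end{prop}

\begin{proof}
Let $g''$ be a plug with $[g'']=[g']^{-1}$ in $\Cc(N)$, and fix a small $\ep$. Transport the given families to $(\La_0^\ep[x],\La_1)$, and insert $g$ by Proposition \ref{prop:ins}. Transport the result to $(\La_0'^{\,\ep}[g'],\La_1')$, and insert $g''$. The last pair is Hamiltonian isotopic to $(\La_0',\La_1')$. By Lemma \ref{lem:split}, the linking class vanishes at the start and at the end. Hence $j_*T[g]+j'_*T'[g'']=0$.
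\end{proof}

\section{Conormal bundles and fillings}

\subsection{Proof of Theorem \ref{teo:con}}

Choose a map $\rho:W\to S^1$ and an embedded loop $c\subset W$ on which $\rho$ has degree $d\neq0$. The normal bundle of $W\subset\R^m$ has a nowhere zero section along $c$, since either its rank is at least $2$ or $W$ is a two-sided hypersurface. As $m\geq5$, an isotopy of $\R^m$ takes $c$ to the unit circle of $\R^2\times\{0\}$, and takes a neighbourhood of $c$ in $W$ into the unit sphere. Cotangent lifts preserve the statement, so we assume that $W$ is in this position.

Exchanging base and fibre coordinates identifies $T^*_W\R^n$ with $L=L_0\times\{p=0\}$, where $L_0\subset T^*\R^m$ is generated by
$$F_0(y,w)=y\cdot w\qquad\text{on }E_0=\R^m\times W.$$
Here $V=\R^m\times W\times W$, and $\rho\times\rho$ defines a map $R:V\to T^2$.

For $y$ on the unit circle, $w=y$ is a nondegenerate maximum of $F_0(y,\cdot)$ near $c$. So $L_0$ contains an exact graph over a neighbourhood of this circle, and along the circle its $W$-coordinate runs through $c$. Let $N\cong S^1\times D^{m-1}$ be a smaller closed tubular neighbourhood of the circle; it is good. Let $\varphi_A$ take this graph to the zero section near $N$. Let $\varphi_B$ take a disc in $L_0$ onto a disc in the zero section whose interior contains $N$. Section \ref{sec:create} gives a standard overlap. The core circle of $A$ corresponds to $c$, and the core circle of $B$ is contractible in the Lagrangian.

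We verify \eqref{eq:star}. Suppose that $L[g]\sim L[g']$, let $[g'']=[g']^{-1}$, and fix a small $\ep$. Start with the framed family $(F_0,x)$, whose self-linking class is $0$. Transport it to $L^\ep[x]$ and insert $g$. Transport the result to $L^\ep[g']$ and insert $g''$. Finally, transport back to $L$. We obtain a framed family $(F,h)$ for $L$, and Proposition \ref{prop:ins} gives
\begin{equation}\label{eq:loop}
\slk(F,h)\in j_*T[g]-j'_*T'[g']+\bar\jmath_*\Pc(N)+\bar\jmath'_*\Pc(N).
\end{equation}

Every family in this chain equals a stabilization of $F_0$ over the complement of a compact set. In each of the Lagrangians, the inclusion of the end $\{x\gg0\}$ is a homotopy equivalence. So the homotopy class of the map from the Lagrangian to $W$ is determined by $F_0$. It follows that $R\circ j$ and $R\circ j'$ both send the core of $N$ to $(d,0)\in\pi_1T^2$. Likewise $R\circ\bar\jmath$ and $R\circ\bar\jmath'$ send it to $(0,d)$.

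By Theorem \ref{teo:HW}(b), the $\Z_2$-vector space $\Pc(T^2)$ has basis $\Z^2\setminus\{0\}$. Apply $R_*$ to \eqref{eq:loop}, and project to the span of the vectors $(i,0)$. By Lemma \ref{lem:diag}, the class $R_*\slk(F,h)$ lies in the span of the vectors $(i,i)$, so the left side becomes zero. The last two terms on the right also become zero. Since $R_*j_*$ sends the basis element $i$ to $(di,0)$, it is injective. Hence $T[g]=T'[g']$, and Lemma \ref{lem:count} gives infinitely many twins which are pairwise not Hamiltonian isotopic.

It remains to treat a compactly supported symplectomorphism $\psi$ taking one twin $L_1$ to another twin $L_2$. Let $\psi_s$ be its conjugate by the translation $p\mapsto p+s$. The coordinate $p$ is bounded on $L_1$, so $\psi_s(L_1)=L_1$ for large $s$. The isotopy $\psi_s\psi^{-1}$ is Hamiltonian because $H^1_c(\R^{2n})=0$. Thus $L_2\sim L_1$.\qed

\subsection{Proof of Corollary \ref{coro:fill}}

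Let $W$ be the unit circle, and return to coordinates $(q,\pi)$ on $T^*\R^n$ in which $L$ is its conormal bundle. All the twins above equal $L$ outside one compact set. Choose a domain
$$X=\{|\pi|^2+U(|q|)\leq C\}$$
containing this set in its interior. Here $U$ is convex, vanishes on a large interval $[0,a]$, and is strictly increasing afterwards.

Let $v=\kappa(|q|)q$, where $\kappa=0$ on $[0,2]$, $\kappa>0$ on $[a,\infty)$, and $\|Dv\|<1$. The sum of $\pi\partial_\pi$ and the cotangent lift of $v$ is a Liouville vector field. It is tangent to $L$ and points out of $X$. The radial Liouville vector field also points out of $X$, so linear interpolation is a homotopy of Liouville domains. By \cite[Proposition 11.8]{CE}, the completion of $X$ is symplectomorphic to the standard $\C^n$, by a map which preserves the Liouville forms at infinity. The twins complete to exact Lagrangians in $\C^n$, conical at infinity over one Legendrian $S^1\times S^{n-2}$.

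Suppose that two of them are Hamiltonian isotopic in the completion. The negative Liouville flow moves each of them by an exact isotopy supported in the interior of $X$. After a long time, it also brings the support of the given isotopy into the interior of $X$. The end is connected, so all the primitives can be kept fixed on it. The two twins are therefore Hamiltonian isotopic inside $X\subset T^*\R^n$, a contradiction.

As $\ep\to0$, every $L^\ep[g]$ converges to the same immersed Lagrangian, in which $A$ is replaced by the graph of $dg_0$. So do the isotopies of Proposition \ref{prop:twin}. After a Hamiltonian isotopy, some closed ray from the origin of $\C^n$ misses this limit, for dimension reasons. Choosing $\ep$ small for each $g$, we obtain twins in the complement of the ray. This complement is the symplectization of $S^{2n-1}\setminus\{\mathrm{pt}\}\cong\R^{2n-1}$.\qed

\section{Cotangent fibres}

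\subsection{Passing to the universal cover}

Write $T^*(S^2\times T^{n-2})=T^*(S^2\times T^{n-3})\times(\R\times\R/\Z)$, where $x$ is the fibre coordinate of the last factor. The cotangent fibre is then $L=L_0\times\{p=0\}$, with $L_0$ a fibre of the first factor.

Let $D_\pm\subset S^2$ be slightly enlarged hemispheres, and put $N=(D_+\cap D_-)\times D^{n-3}$. This manifold is good. We work over the product of $S^2$ with a ball in $T^{n-3}$, chosen to contain $N$ and the base point of $L_0$. Let $\varphi_A$ and $\varphi_B$ take discs in $L_0$ onto neighbourhoods of $D_+\times D^{n-3}$ and $D_-\times D^{n-3}$ in the zero section. Section \ref{sec:create} gives an overlap which runs around the cylinder. The core circles of $A$ and $B$ bound discs in the Lagrangian which project to the two hemispheres.

The universal cover is $T^*M$ with $M_0=S^2\times\R^{n-3}$. Choose a lift of the overlap. Its sheets lie on two different lifts $\La_0,\La_1$ of the Lagrangian. Each lift moves only in a compact set, so
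$$(\La_0,\La_1)\sim(L_0\times\{p=1\},\ L_0\times\{p=0\}).$$
After a Hamiltonian diffeomorphism, as in Section \ref{sec:create}, the overlap of this pair is standard.

The corresponding lifts of $L[g]$ are $\La_0[g]$ and a modification of $\La_1$. The latter takes place in another lift of $\Omega$, which meets $\La_0\cup\La_1$ in only one sheet. It can therefore be undone by a Hamiltonian isotopy of the pair. Hence $L[g]\sim L[g']$ implies
\begin{equation}\label{eq:pairs}
(\La_0[g],\La_1)\sim(\La_0[g'],\La_1).
\end{equation}

\subsection{Proof of Theorem \ref{teo:fib}}

Assume \eqref{eq:pairs}. Choose a compact $K\subset T^*M_0$ such that $K\times\R^2$ contains the overlap, the two discs, and the supports of all the isotopies above. We may replace $L_0$ by any immersed Lagrangian which agrees with it near $K$. The pair remains disjoint and split, and \eqref{eq:pairs} still holds. We now find a replacement which has a generating family.

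Let $E_0=S^3\times\R^{n-3}\to M_0$ be the Hopf bundle, and regard $E_0$ as an open subset of $\R^n$. Let $e_0$ lie over the base point of $L_0$, and consider the function $C|e-e_0|^2$. For large $C$, the fibrewise critical points whose image lies near $K$ are close to $e_0$. Near $e_0$ the function is fibrewise nondegenerate, and its fibrewise critical value has a nondegenerate minimum. So near $K$ it generates the graph $\eta=Cy$, in suitable coordinates centred at the base point.

The flow of a cutoff of $\pm|\eta|^2/2C$ takes this graph to $L_0$ near $K$. Perturb the function away from $e_0$ to achieve transversality, and transport it by this flow. We obtain a family $F_0$ which generates the required replacement.

The families $F_0+x$ and $F_0$ have slopes $1$ and $0$. After transport they generate $(\La_0,\La_1)$, so Proposition \ref{prop:pair} gives $j_*T[g]=j'_*T'[g']$.

Let $R:V\to S^1$ send two points of a Hopf fibre to their ratio. Any generating families for $(\La_0[x],\La_1)$ or $(\La_0[g'],\La_1)$ trivialize the Hopf bundle over the two discs, which project to the hemispheres. Along the core of $N$, the maps $R\circ j$ and $R\circ j'$ are the clutching functions of such trivializations. So they have the same degree, equal to $\pm1$. Applying $R_*$ gives $T[g]=T'[g']$, and Lemma \ref{lem:count} finishes the proof.\qed

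\section{Closed Lagrangians}

\subsection{Definition of the Lagrangian}

Let $\bar\ell=(-1,1)\subset S$, and let $\ell$ be a lift to the universal cover $\widetilde S$. Choose coordinates $(x,t)$ on $\widetilde S\cong\R^2$ with $\ell=\{t=0\}$. Integrating the area density in $t$ gives an area-preserving embedding $\widetilde S\to T^*\R$ which takes $\ell$ onto $\{p=\frac12\}$. After an area-preserving rescaling, we may assume that the rectangle $R=[-\delta,\delta]\times[-1,2]$ lies in $\widetilde S$. We may also assume that $R$ projects injectively to $S$, and that its image meets $\bar\ell$ only in its central segment.

Choose a simple closed curve $\gamma\subset S\setminus\bar\ell$ which surrounds $[-1,1]$ and meets the image of $R$ exactly in the segments $\{p=0\}$ and $\{p=1\}$. The ends of $S$ have infinite area. By pushing $\gamma$ towards infinity or towards a puncture, we make it exact.

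Put $L=\gamma\times M_0$. Let $N=S^1\times D^{m-1}\subset T^m$ in the first case of Theorem \ref{teo:closed}, and $N=N_3\times D^{m-3}\subset N_3\times T^{m-3}$ in the second. Then $N$ is good, and $L$ has an overlap over $R$. The inclusion $N\to M_0$ has a left homotopy inverse, so $\Pc(N)\to\Pc(M_0)$ is injective. We take $E_0=V=M_0$.

\subsection{Proof of Theorem \ref{teo:closed}}

Let $\gamma_0$ and $\gamma_1$ be the lifts of $\gamma$ through the upper and lower segments of $R$. They lie on opposite sides of $\ell$. Let $\widetilde L_i[g]$ be the corresponding lifts of $L[g]$.

Suppose that a Hamiltonian isotopy takes $L[g]$ to $L[g']$, and let $\widetilde\varphi$ be the time one map of its lift to $\widetilde S\times T^*M_0$. This map commutes with deck transformations. The subgroup $\langle\gamma\rangle$ is its own normalizer in the free group $\pi_1S$, so a lift of the Lagrangian is determined by its stabilizer. Hence $\widetilde\varphi(\widetilde L_i[g])=\widetilde L_i[g']$.

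We reduce to compact supports. Only a compact part of $\ell$ lies under the support of the lifted isotopy. Let $U\subset\widetilde S$ be a relatively compact neighbourhood of this part and of $R$. Cut off the lifted Hamiltonian by a function on $\widetilde S$, so that the new time one map $\varphi$ has compact support and $\varphi^{-1}=\widetilde\varphi^{-1}$ over $U$. Let $D_0\subset\widetilde S$ be a compact set containing $U$ and the projection of this support. Let $D$ be the union of $D_0$ and the finitely many deck translates of $R$ which meet it.

Choose a large disc containing $D$ and the smallest subarc of each $\gamma_i$ which contains $\gamma_i\cap D$. Follow the two ends of this subarc until they leave the disc, and reroute them outside it. In this way we replace $\gamma_i$ by an embedded line $\gamma_i'\subset T^*\R$ such that:
\begin{itemize}
\item $\gamma_i'\cap D=\gamma_i\cap D$, and $\gamma_i'$ lies on the same side of $\ell$ as $\gamma_i$;
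\item $\gamma_0'\sim\{p=1\}$ and $\gamma_1'\sim\{p=0\}$.
\end{itemize}
The second condition is achieved by adjusting the enclosed area outside the disc. The pair $\La_i=\gamma_i'\times M_0$ is split and has a standard overlap over $R$. By Lemma \ref{lem:lift} it has generating families of slopes $1$ and $0$.

Let $\La_i^*$ be obtained from $\La_i$ by the same changes of sheets as in $\widetilde L_i[g]$, over those translates of $R$ which meet $D_0$. A translate $R'\neq R$ is disjoint from $\ell$, and its two segments lie on different lifts of $\gamma$. So at most one of them belongs to $\gamma_0'\cup\gamma_1'$, and the change over $R'$ is a Hamiltonian isotopy of the pair. Thus
$$(\La_0^*,\La_1^*)\sim(\La_0[g],\La_1).$$

Over $D_0$ we have $\La_i^*=\widetilde L_i[g]$. Hence $\varphi(\La_i^*)$ agrees with $\widetilde L_i[g']$ over $U$, and it has no points over $\ell\setminus U$. Therefore
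$$\varphi(\La_0^*,\La_1^*)=(\La_0'[g'],\La_1')$$
for a pair $(\La_0',\La_1')$ with the same standard overlap, which is disjoint from $\{p=\frac12\}$. Each $\La_i'$ is connected and equals $\La_i$ at infinity. So this pair is split.

Proposition \ref{prop:pair} now applies, with $j$ and $j'$ both equal to the inclusion $N\to M_0$. This inclusion is injective on $\Pc$, so \eqref{eq:star} holds. Lemma \ref{lem:count} finishes the proof.\qed

\end{document}
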